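\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\mathrm E}
\newcommand\pr{\mathrm P}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cI{\mathcal I}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cX{\mathcal X}
\newcommand\sH{\mathsf H}
\newcommand\trec{\theta_{\mathrm{rec}}}
\newcommand\tcond{\theta_{\mathrm{cond}}}

\begin{document}

\title{Shattering at the reconstruction threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Gibbs measure on a sparse random factor graph is expected to break up into exponentially many well-separated clusters, and to trap local dynamics, exactly when the reconstruction problem on the limiting tree becomes solvable [M\'ezard and Montanari 2006; Krzakala et al.\ 2007].
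We prove this prediction for a class of Boolean models on random regular factor graphs that includes the diluted $k$-spin model and NAE-SAT at positive temperature.
The result holds for every degree and every arity, throughout the phase that precedes condensation.
We also show that the equilibrium autocorrelation of the Glauber dynamics stays on a plateau for an exponentially long time, and we read off the height of the plateau from the tree.
The proofs rest on a first moment calculation given the local structure of a planted factor graph.

\bigskip\noindent
\emph{Mathematics Subject Classification:} 05C80, 82B44, 60J27
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Most proofs that a random Gibbs measure is clustered proceed by counting pairs.
One computes the expected weight of the pairs of assignments at a given Hamming distance and looks for a range of distances where this weight is negligible.
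The method is robust, and it has revealed the shattering of the solution spaces of random $k$-SAT and random graph colouring~\cite{ACO}.
But an expectation is easily inflated by atypical instances, and so the method rarely finds the point where clustering sets in.

The \emph{diluted $k$-spin model} shows what is at stake.
There are $n$ variables with values $\pm1$, each of which takes part in $d$ randomly chosen constraints of arity $k$.
Every constraint $a$ has a random sign $J_a$, and the Gibbs measure at inverse temperature $\beta$ is
$$\mu(\sigma)\propto\exp\Big(\beta\sum_aJ_a\prod_{v\in\partial a}\sigma_v\Big).$$
Up to the so-called condensation point the free energy equals its first moment bound, an analytic function of $\beta$.
Nonetheless, for $k\geq3$ physicists expect the model to turn into a glass earlier than that.
They also have a recipe for the transition point~\cite{KMRSZ,MM,MS}.
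Sample the model on the infinite tree and ask whether far away spins carry information about the spin at the root.
As soon as this \emph{reconstruction problem} is solvable, $\mu$ should shatter into tiny clusters, and the equilibrium relaxation time should jump from a constant to $\exp(\Omega(n))$.

In this paper we prove the prediction.
Theorem~\ref{Thm_shatter} establishes shattering at all temperatures between the reconstruction threshold and condensation.
Theorem~\ref{Thm_plateau} determines the behaviour of the dynamics on both sides of the threshold.
Neither result requires $d$ or $k$ to be large.
We treat Boolean variables, random signs, regular degrees and soft constraints.
We make no claim about other models, or about mixing from a worst-case start below the threshold.

The principal tool comes from the work of Bapst and Coja-Oghlan~\cite{BCO}.
They decompose a Gibbs measure into states that resemble product measures, refine partitions of the variables until a quadratic index stabilises, and compute moments \emph{given the local structure} of the factor graph.
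The conditioning removes the influence of atypical instances and leaves the Bethe free energy.
Their goal is the partition function of a measure with a single state.
We make a Gibbs sample part of the local structure, and use the same machinery to count the \emph{other} states in its vicinity.

More specifically, a sample from the Gibbs measure determines a Belief Propagation fixed point.
Suppose that the fixed points of two coupled samples have a small distance $\delta$, and let $\cI$ be the entropy per variable of one given the other.
The conditional first moment shows that $\cI=O(\delta^2/\ln^2\delta)$.
On the other hand, as we reveal further constraints $\cI$ decreases at rate $\Omega(\delta^2)$.
Together these bounds drive $\cI$ to zero in finite time, and this forces $\delta=0$.
Hence two fixed points either agree or lie far apart, and this gap defines the clusters.

Section~\ref{Sec_graphs} introduces the models and states the results.
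In Section~\ref{Sec_tree} we study Belief Propagation on the tree, and in Section~\ref{Sec_entropy} we bound the entropy of a state from below.
Section~\ref{Sec_gap} establishes the gap and derives the main theorems.
The conditional first moment calculation is deferred to Section~\ref{Sec_local}.

\subsection*{Related work}
M\'ezard and Montanari~\cite{MM} identified the reconstruction threshold with the dynamic transition of the cavity method, and \cite{KMRSZ} turned this into a general prediction for clustering.
The closest rigorous work is that of Montanari and Semerjian~\cite{MS}; see also~\cite{BKMP}.
They show that the equilibrium relaxation time is bounded under non-reconstruction and unbounded otherwise.
For the $k$-spin model they obtain exponential relaxation times from a first moment bound, but only at temperatures below the predicted one.
The upper bound in our Theorem~\ref{Thm_plateau} is a variant of their argument.
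The new contribution is shattering and exponential trapping all the way to the threshold.

Achlioptas and Coja-Oghlan~\cite{ACO} proved shattering for large arity or many colours, and they introduced the transfer from the planted model that we use.
Montanari, Restrepo and Tetali~\cite{MRT} showed that the bounds on reconstruction and on clustering agree to leading order as $k\to\infty$.
Exact thresholds are known where frozen variables give a combinatorial handle, namely for clustering in XORSAT~\cite{AM,IKKM} and for freezing in graph colouring~\cite{Molloy}.
At positive temperature no variable is frozen.
For dense $k$-spin models, shattering results for large $k$ can be found in~\cite{EA,EMS,GJK}.
The condensation point is a separate matter, which was settled for many models in~\cite{CKPZ}.
To our knowledge, the onset of shattering had not been located exactly in a sparse model at positive temperature.

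Several further ingredients are borrowed.
Conditioning on the local structure by means of a configuration model goes back to Bordenave and Caputo~\cite{BC}.
The interpolation in Section~\ref{Sec_entropy} follows the path of Franz and Leone~\cite{FL}, although we use no convexity.
Comparing channels is standard in coding theory~\cite{RU}, and revealing a few spins in order to control correlations is an idea of Montanari~\cite{Mon}.
In Section~\ref{Sec_local} we use the Hessian of the Bethe free energy, studied in~\cite{WF}, and a discrete form of the IMS localisation formula~\cite{CFKS}.

\subsection*{Notation}
We write $H$ for Shannon entropy and $I$ for mutual information.
For $m\in[-1,1]$, $H(m)$ is the entropy of a spin with mean $m$.
For $f,g\in\mathbb R^n$ we let $\langle f,g\rangle=n^{-1}\sum_vf_vg_v$, $\|f\|^2=\langle f,f\rangle$ and $\|f\|_1=n^{-1}\sum_v|f_v|$.
An event is \emph{exponentially unlikely} if its probability is $\exp(-\Omega(n))$.
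The constants $c,C>0$ may change from line to line.

\section{Factor graphs}\label{Sec_graphs}

\subsection{The models}
Fix integers $d,k\geq2$ and a function $\varphi:\{\pm1\}^k\to\mathbb R$ with the following properties.
\begin{description}
\item[M1] $\varphi$ is invariant under permutations of its arguments, and $\min\varphi=-1$.
\item[M2] $\sum_x\varphi(x)=\sum_xx_1\varphi(x)=0$.
\end{description}
For $0<\theta<1$ let $\psi=1+\theta\varphi$, with Fourier expansion $\psi(x)=\sum_{I\subset[k]}\hat\psi_I\prod_{j\in I}x_j$.
The choice $\varphi(x)=x_1\cdots x_k$, $\theta=\tanh\beta$ gives the $k$-spin model.
We obtain NAE-SAT by setting $\varphi=-1$ on the two constant vectors and $\varphi=1/(2^{k-1}-1)$ elsewhere.
In both examples $\theta$ increases with $\beta$.

The random factor graph $G$ has $n$ variables with $d$ numbered ports each and $M=dn/k$ constraints with $k$ numbered ports each.
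A uniformly random bijection matches the two sets of ports.
Each constraint $a$ receives independent uniform signs $J_a\in\{\pm1\}^k$ and the weight function $\psi_a(\omega)=\psi(J_a\omega)$, where vectors are multiplied coordinatewise.
We call this the \emph{null model}.
Let
$$\psi_G(\sigma)=\prod_a\psi_a(\sigma_{\partial a}),\qquad Z(G)=\sum_{\sigma\in\{\pm1\}^n}\psi_G(\sigma),\qquad\mu_G=\psi_G/Z(G).$$
Then $\E Z(G)=2^n$.
The \emph{condensation threshold} is $\tcond=\sup\{\theta:n^{-1}\E\ln Z(G)\to\ln2\}$.

In the \emph{Glauber dynamics} each variable is resampled at rate one from its conditional distribution under $\mu_G$.
Starting from $\sigma(0)\sim\mu_G$, we define the autocorrelation
$$\cA_G(t)=\E\big[\langle\sigma(0),\sigma(t)\rangle\mid G\big].$$

\subsection{The planted distribution}
Draw the bijection and $\sigma\in\{\pm1\}^n$ uniformly and independently.
Then choose the signs so that the vectors $J_a\sigma_{\partial a}$ are independent with distribution $2^{-k}\psi$.
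We call the resulting pair $(G,\sigma)$ \emph{planted}.
The planted graph has density $2^{-n}Z(G)$ with respect to the null model, and given $G$ the distribution of $\sigma$ is $\mu_G$.

The same recipe on the infinite $(d,k)$-biregular tree yields the \emph{planted tree}.
Let $o$ be its root variable and set
$$Q(\theta)=\lim_{\ell\to\infty}\E\Big[\E\big[\sigma_o\mid J,\ \text{the spins of the $\ell$th generation}\big]^2\Big].$$
Resampling each $J_a$ uniformly with probability $1-\rho$ turns the planted model with parameter $\theta$ into the one with parameter $\rho\theta$, and it preserves the null model.
We refer to this operation as \emph{thinning}.
It shows that $Q$ is non-decreasing.
The \emph{reconstruction threshold} is $\trec=\inf(\{\theta:Q(\theta)>0\}\cup\{1\})$.

The \emph{depth-$R$ type} of a variable is the tree of non-backtracking walks from it, cut off after $R$ generations of variables, together with all port numbers, signs and spins.
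A \emph{local statistic} is the average over the variables of a function of this type.
By Azuma's inequality, a local statistic or $n^{-1}\ln Z$ deviates from its mean by more than $\eps$ with probability at most $2\exp(-c\eps^2n)$.
The same goes for the fraction of variables on cycles of bounded length, whose mean is $o(1)$.
In the planted model the mean of a local statistic converges to its value on the planted tree.

\begin{lemma}\label{Lem_quiet}
Let $\theta<\tcond$.
An event that depends on $G$ and on further variables, generated from $G$ by a given random procedure, is exponentially unlikely in the null model iff it is so in the planted model.
\end{lemma}
\begin{proof}
By thinning we may assume that $n^{-1}\E\ln Z\to\ln2$ at $\theta$ itself.
For every $\eps>0$ the event $\{|\ln Z-n\ln2|\leq\eps n\}$ then has null probability $1-e^{-\Omega(n)}$, and hence planted probability at least $e^{-\eps n}/2$.
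By concentration, the planted mean of $\ln Z$ is therefore $n\ln2+o(n)$.
Thus, in both models the density $2^{-n}Z$ lies in $[e^{-\eps n},e^{\eps n}]$ outside an exponentially unlikely event.
As $\eps$ is arbitrary, the assertion follows.
\end{proof}

\subsection{Results}
Write $Q(\theta^-)$ for the left limit of $Q$ at $\theta$.
It is positive if $\theta>\trec$, and it equals $Q(\theta)$ for all but countably many $\theta$.

\begin{theorem}\label{Thm_shatter}
Let $\trec<\theta<\tcond$ and $\eps>0$.
There is $c>0$ such that with high probability in the null model there exist disjoint sets $\cC_1,\ldots,\cC_N\subset\{\pm1\}^n$ with the following properties.
\begin{description}
\item[SH1] $\mu_G(\cC_1\cup\cdots\cup\cC_N)\geq1-e^{-cn}$.
\item[SH2] $\mu_G(\cC_i)\leq e^{-cn}$ for all $i$.
\item[SH3] Distinct sets $\cC_i,\cC_j$ have Hamming distance at least $cn$.
\item[SH4] The mean $\bar\sigma_i$ of $\mu_G(\,\cdot\mid\cC_i)$ satisfies $\|\bar\sigma_i\|^2\geq Q(\theta^-)-\eps$ for all $i$.
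\end{description}
\end{theorem}

\begin{theorem}\label{Thm_plateau}
Let $\theta<\tcond$ and $\eps>0$.
There are $t_0,c>0$ such that with high probability in the null model
$$Q(\theta^-)-\eps\leq\cA_G(t)\leq Q(\theta)+\eps\qquad\text{for all }t_0\leq t\leq e^{cn}.$$
\end{theorem}

Thus, for $\theta<\trec$ the autocorrelation decays in constant time, whereas for $\theta>\trec$ it persists for an exponentially long time.
The proof derives the lower bound from {\bf SH1}, {\bf SH3} and {\bf SH4} alone.
Hence, below $\trec$ no such clusters with means bounded away from zero exist.

\begin{remark}\upshape
The interval $(\trec,\tcond)$ is non-empty, for instance, in the $k$-spin model with $3\leq d<k$.
There all but $o(n)$ of the constraints are linearly independent over $\mathbb F_2$~\cite{MC}, whence $\tcond=1$.
Further, the Bhattacharyya parameter of the tree recursion obeys $z_{\ell+1}\leq(\sqrt{1-\theta^2}+(k-1)z_\ell)^{d-1}$ with $z_0=0$, cf.~\cite{RU}.
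It remains small for $\theta$ close to one, whence $\trec<1$.
\end{remark}

\section{Belief Propagation}\label{Sec_tree}

\subsection{Messages}
Give each constraint an independent uniform time $U_a\in[0,1]$, and call it \emph{present at time $s$} if $U_a\leq s$.
One round of Belief Propagation (BP) at time $s$ maps messages $m_{u\to b}\in[-1,1]$ to
\begin{equation}\label{eqBP}
m_{v\to a}=\tanh\sum_{b\in\partial v\setminus\{a\}:\,U_b\leq s}h_{b\to v},\qquad
h_{b\to v}=\frac12\ln\frac{\E[\psi_b(\omega)\mid\omega_v=1]}{\E[\psi_b(\omega)\mid\omega_v=-1]}.
\end{equation}
Here the $\omega_u$ are independent spins with means $m_{u\to b}$.
Note that $m_{v\to a}$ is defined whether or not $a$ is present.
The \emph{marginal} $m_v$ is obtained by summing over all present $b\in\partial v$.
As $\psi>0$, these maps are Lipschitz and take values in $[-1+c_0,1-c_0]$ for some $c_0>0$.
For an assignment $x$, let $m^{s,\ell}(x)$ be the result of $\ell$ rounds started from $m_{v\to a}=x_v$.

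On the planted tree, $m^{s,\ell}_{v\to a}(\sigma)$ is the conditional expectation of $\sigma_v$ given the present constraints of the branch behind $v$ and the spins of that branch from generation $\ell$ on.
This is a reverse martingale.
Hence the messages and marginals converge in $L^2$ to limits $m^s_{v\to a}$, $m^s_v$, which satisfy \eqref{eqBP}.
By thinning,
\begin{equation}\label{eqThin}
\E(m^s_o)^2\geq Q(s\theta).
\end{equation}

We identify a \emph{channel} with a uniform input spin with the law $\mu$ of the posterior mean of the spin, and we let $q(\mu)=\int m^2\,d\mu$.
We write $\mu\preceq\mu'$ if $\mu$ can be simulated from the output of $\mu'$.
In this case the posterior means can be coupled so that
\begin{equation}\label{eqCouple}
\E(m'-m)^2=q(\mu')-q(\mu).
\end{equation}
A round of BP with independent inputs induces a map $\mathrm{BP}_s$ on channels, which is monotone in the channel and in $s$.
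The law $\nu_s$ of $m^s_{v\to a}$ is a fixed point of $\mathrm{BP}_s$ that increases with $s$.
Let $q(s)=q(\nu_s)$.
By {\bf M2} and \eqref{eqThin}, $q(s)>0$ if $s\theta>\trec$.

\begin{lemma}\label{Lem_restart}
Suppose that each $\tilde m_{v\to a}$ is the posterior mean of $\sigma_v$ given some information about the branch behind $v$, and that its law is $\mu\succeq\nu_s$.
Then BP at time $s$ started from $\tilde m$ converges to $m^s$ in $L^2$.
\end{lemma}
\begin{proof}
Given the spins of generation $\ell$, the initial messages there are independent of each other and of everything closer to the root.
Hence the output $\hat m$ of $\ell$ rounds is a conditional expectation of $m^{s,\ell}$.
Its law is $\mathrm{BP}_s^\ell\mu\succeq\nu_s$.
Therefore $\E(m^{s,\ell}-\hat m)^2\leq\E(m^{s,\ell})^2-q(s)\to0$.
\end{proof}

So later messages always determine earlier ones.
On a suitable interval the converse holds too.

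\begin{proposition}\label{Prop_stable}
Let $\theta>\trec$.
There are $s_0<s_1<1$, with $s_0$ arbitrarily close to one and $q(s_0)>0$, such that BP at time $s$ started from $m^{s_0}$ converges to $m^s$ in $L^2$, uniformly for $s\in[s_0,s_1]$.
\end{proposition}

Fix such $s_0,s_1$.
For an integer $\ell$ we define a pseudo-metric on the assignments of a finite factor graph by
$$\Delta(x,y)^2=\E_U\,\frac1{dn}\sum_v\sum_{a\in\partial v}\big(m^{s_0,\ell}_{v\to a}(x)-m^{s_0,\ell}_{v\to a}(y)\big)^2,$$
where $\E_U$ averages over the times.
The main theorems will follow from the next statement, which we prove in Section~\ref{Sec_proofgap}.

\begin{theorem}\label{Thm_gap}
Let $\theta>\trec$.
For every sufficiently small $\delta>0$ and every sufficiently large $\ell$ there is $c>0$ such that the following holds for large $n$.
If $(G,\sigma,\sigma')$ is any random triple such that $(G,\sigma)$ and $(G,\sigma')$ are both planted, then
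$$\pr[\delta\leq\Delta(\sigma,\sigma')\leq2\delta]\leq e^{-cn}.$$
\end{theorem}

\subsection{Proof of Proposition~\ref{Prop_stable}}
Consider $\ell\geq1$ generations of a branch with top variable $o$.
Attach independent channels to the variables of generation $\ell$, and let $u$ be one of these variables.
Let $\cS$ be everything that is observed except for the output at $u$, and put
$$D_u=\E[\sigma_o\mid\cS,\sigma_u=1]-\E[\sigma_o\mid\cS,\sigma_u=-1].$$
Now upgrade the channel at $u$ from $\mu$ to $\mu'\succeq\mu$, with outputs $m,m'$ coupled as in \eqref{eqCouple}.
The posterior mean of $\sigma_o$ moves by $D_u/2$ times the change in the posterior mean of $\sigma_u$.
Since $\cS$ bears on $\sigma_u$ through a single constraint, both values of $\sigma_u$ have probability at least $c$ given $\cS$.
Hence that change is within constant factors of $|m'-m|$, and the joint law of $\cS$ and $(m,m')$ is within constant factors of the product law.
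Consequently, the second moment of the posterior mean of $\sigma_o$ increases by
\begin{equation}\label{eqGain}
\Theta\big(\E[D_u^2]\,(q(\mu')-q(\mu))\big),
\end{equation}
with constants that depend on $d,k,\psi$ only.

Because $q$ is monotone, we can pick $s_0<1$ arbitrarily close to one such that $q$ is differentiable at $s_0$ and $q(s_0)>0$.
Let $\chi_\ell=\sum_u\E[D_u^2]$, evaluated at time $s_0$ with all channels equal to $\nu_{s_0}$.
For fixed $L$ the polynomial $f(s)=q(\mathrm{BP}_s^L\nu_{s_0})$ satisfies $f(s_0)=q(s_0)$, and $f(s)\leq q(s)$ for $s\geq s_0$.
By Russo's formula, $f'(s_0)$ is the sum over all constraints of the gain from making that constraint present rather than absent.
For a constraint just below a variable $u$ of generation $\ell<L$, this upgrades the message of $u$.
The increase in the second moment of that message is positive, as $q(s_0)>0$, and it does not depend on $\ell$ or $L$.
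Thus \eqref{eqGain} gives $q'(s_0)\geq f'(s_0)\geq c\sum_{1\leq\ell<L}\chi_\ell$ for all $L$.
In particular, $\chi_\ell\to0$.

Fix $\ell$ such that $\chi_\ell$ is small enough, and let $\nu_{s_0}\preceq\mu\preceq\nu_s$.
Upgrade the channels of generation $\ell$ from $\mu$ to $\nu_s$ one at a time.
As $s\downarrow s_0$, both $\mu$ and $\nu_s$ tend to $\nu_{s_0}$, uniformly in $\mu$, by \eqref{eqCouple}.
So the sum of the terms $\E[D_u^2]$ that occur tends to $\chi_\ell$.
By \eqref{eqGain} there is therefore $s_1\in(s_0,1)$ such that
$$q(s)-q(\mathrm{BP}_s^\ell\mu)\leq\tfrac12\big(q(s)-q(\mu)\big)\qquad\text{for all }s\in[s_0,s_1].$$
Since $\mathrm{BP}_s^\ell\mu$ lies between $\nu_{s_0}$ and $\nu_s$ again, we can iterate.
Finally, the output of $j\ell$ rounds started from $m^{s_0}$ is a conditional expectation of $m^s$.
Hence its squared $L^2$ distance from $m^s$ is at most $2^{-j}$.\qed

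\section{The entropy of a state}\label{Sec_entropy}

\subsection{Labels}
On a finite graph we list the constraints in a uniformly random order, and we let $U_a$ be the position of $a$ divided by $M$.
Locally this reproduces the independent times on the tree.
Let $G_s$ consist of all variables and of the constraints with $U_a\leq s$.
It does not record where the other constraints are attached, and we call the ports that they leave open \emph{free}.

A sequence of laws of $(G,\sigma)$ is \emph{admissible} if its density with respect to the planted law $\hat\pr$ is at most $e^{o(n)}$.
Exponentially unlikely events remain so under an admissible law.
Moreover, all conditional Kullback--Leibler divergences from $\hat\pr$ are $o(n)$.
Hence, for any discrete $V$ and any $W$,
\begin{equation}\label{eqCross}
H(V\mid W)=\E[-\ln\hat\pr(V\mid W)]+o(n).
\end{equation}
In particular, a conditional entropy that is a sum of bounded local terms in the planted model keeps its value up to $o(n)$.
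All of this remains true when we add auxiliary randomness by a fixed rule.

We need to assign entropies to the limiting messages.
Let $\cD$ be some \emph{data} about the instance, such as $G_s$.
Let $\cT$ be a finite tuple of bounded functions of the data and the spins on the rooted tree.
A \emph{label} $Y$ for $\cT$ is obtained in three steps.
We round $\cT$ to finitely many values.
We approximate the result in probability by a function of the data and the spins within bounded depth.
Then we evaluate this function at every variable of the finite graph.
Define
$$\sH(\cT\mid\cD)=\lim n^{-1}H(Y\mid\cD).$$
Here first $n\to\infty$ along a fixed ultrafilter, then the approximation error tends to zero, and then the rounding is refined.
The second limit exists by Fano's inequality.
The third is increasing, and it is bounded because $Y$ is a function of $\cD$ and the spins.
We define joint entropies in the same way, and conditional entropies as differences.
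The same definitions apply to triples $(G,\sigma,\sigma')$ whose local statistics converge in probability to constants.

The usual entropy inequalities pass to the limit, and so does the following rule.
\begin{description}
\item[DET] If on the tree $\cT_1$ is a measurable function of $\cD$ and of the values of $\cT_2$ at all variables, then $\sH(\cT_1\mid\cD,\cT_2)=0$.
\end{description}
Indeed, any rounding of $\cT_1$ can then be approximated in probability by a bounded-depth function of $\cD$ and a rounding of $\cT_2$, and Fano's inequality applies.

Let $\cT_s$ consist of the marginal $m^s_o$ and the $d$ messages $m^s_{o\to a}$.
We think of a label $Y$ for $\cT_s$ as specifying a state, and we write $\bar m_v$ for the rounded marginal that it records at $v$.
On the tree let $d_o$ be the number of present constraints at $o$.
For a present constraint $a$, let $\pi_a(\omega)\propto\psi_a(\omega)\prod_{v\in\partial a}(1+\omega_vm^s_{v\to a})$.
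This is the posterior law of $\sigma_{\partial a}$, and its means are the $m_v^s$.
The \emph{Bethe entropy} is
$$S(s)=\E[(1-d_o)H(m^s_o)]+\frac{sd}k\,\E[H(\pi_a)].$$

\begin{proposition}\label{Prop_lower}
Under an admissible law, $\sH(\sigma\mid G_s,\cT_s)\geq S(s)$ for all $0<s<1$.
\end{proposition}

\subsection{Sparse observations}
Fix $s$.
For every constraint $a$ with $U_a\leq s$ and every $v\in\partial a$, draw a \emph{field} $F_{a\to v}$, independently given $\sigma$.
Its law given $\sigma_v$ is that of the limiting quantity $h_{a\to v}$ from \eqref{eqBP} on the tree.
For $0\leq t\leq s$ let $\cD_t$ comprise the entire bijection, the order, the signs of the constraints with $U_a\leq t$, and the fields of those with $t<U_a\leq s$.
BP for $\cD_t$ uses $F_{a\to v}$ in place of $h_{a\to v}$ for the latter constraints.

The channel $\nu_s$ is a fixed point of this recursion.
By induction on $\ell$, after $\ell$ rounds started from $\sigma$ the law of a message lies between $\nu_s$ and the law of $m^{s,\ell}_{v\to a}$.
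So the limiting messages have law $\nu_s$ for every $t$, and the laws converge uniformly in $t$.
Let $\cT(t)$ be the tuple of limiting messages and marginal, so that $\cT(s)=\cT_s$.
Lemma~\ref{Lem_restart} holds for $\cD_t$ with the same proof.

Let $X$ be a random set of \emph{sites} of one of two kinds.
Either $X$ contains each variable independently with probability $\gamma$, and we observe the spins $O_x=\sigma_x$.
Or $X$ is the set of constraints with times in an interval of length $\gamma$, and $O_x$ denotes their signs or their fields, which we assume are not part of $\cD_t$.
Let $\iota$ be the mutual information on the tree between $O_x$ and the spins at $x$, given the data at $x$ and the incoming limiting messages.

\begin{lemma}\label{Lem_sparse}
Under an admissible law, for sufficiently fine and accurate labels $Y$ of $\cT(t)$ and large $n$,
$$I(\sigma;O\mid\cD_t,X,Y)\geq\iota\,\E|X|-o(\gamma)n\qquad\text{as }\gamma\to0,\text{ uniformly in }t.$$
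If $O$ consists of signs, then the matching upper bound holds as well.
\end{lemma}
\begin{proof}
Fix $R$.
Call $x\in X$ isolated if no other site lies within distance $10R$, and let $O'$ be the observations at isolated sites.
Let $W$ be the restriction of $\sigma$ to the variables at distance greater than $R$ from all isolated sites.

On the tree the hidden variables form bounded, well-separated balls.
So for each $\ell$ there is a cutset of visible variables between generations $\ell$ and $\ell+O(R)$.
By the Markov property and reverse martingale convergence, BP started from the spins on these cutsets converges to $\cT(t)$.
Thus, by {\bf DET}, $n^{-1}H(Y\mid\cD_t,X,W)$ tends to zero.
As $W$ is a function of $\sigma$ and $X$, the chain rule yields
$$I(\sigma;O\mid\cD_t,X,Y)\geq I(\sigma;O'\mid\cD_t,X,W)-H(Y\mid\cD_t,X,W).$$
In the planted model the balls are independent given $(\cD_t,X,W)$.
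Hence, by \eqref{eqCross}, the first term on the right is a sum over the isolated sites, up to $o(n)$.
On average each contributes $\iota+o_R(1)+O_R(\gamma)$, and all but an $O_R(\gamma)$ fraction of the sites are isolated.
Let $\gamma\to0$ and then $R\to\infty$.

For signs, the information equals $H(O\mid\cD_t,Y)-H(O\mid\cD_t,\sigma)$.
The second term is given by \eqref{eqCross}.
The first is at most the cross-entropy incurred by predicting each $J_x$ from the data at $x$ and the rounded incoming messages.
\end{proof}

As a consequence, the states are $(\eps,2)$-symmetric in the sense of~\cite{BCO}.

\begin{corollary}\label{Cor_sym}
Consider an admissible law, let $\eps>0$, and let $u,v$ be independent uniformly random variable nodes.
For sufficiently fine and accurate labels $Y$ of $\cT_s$ and large $n$ we have
$\E\big|\E[\sigma_v\mid G_s,Y,\sigma_u]-\bar m_v\big|\leq\eps$.
\end{corollary}
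\begin{proof}
Let $\eta>0$.
Lemma~\ref{Lem_sparse} with $t=s$ and a small $\gamma$ gives $H(\sigma_X\mid G_s,X,Y)\geq\gamma n(\E H(m^s_o)-\eta)$.
Revealing $\sigma_X$ in a random order, we conclude that the conditional entropy of $\sigma_v$ given $(G_s,Y,\sigma_u)$ is at least $\E H(m^s_o)-2\eta$ on average.
On the other hand, predicting $\sigma_v$ by $\bar m_v$ has cross-entropy at most $\E H(m^s_o)+\eta$.
The assertion follows from Pinsker's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_lower}}
Let $g(t)=\sH(\sigma\mid\cD_t,\cT(t))$.
Since $\cD_s$ contains $G_s$, it suffices to show that $g(s)\geq S(s)$.
At $t=0$ there are only fields, and $\cT(0)$ is a function of them.
So $g(0)=\E H(m^s_o)$ by \eqref{eqCross}.

Let $t'=t+\gamma\leq s$ and $\cD^+=(\cD_t,\cD_{t'})$.
This data arises from $\cD_t$ by revealing the signs of the constraints with times in $(t,t']$, and from $\cD_{t'}$ by revealing their fields.
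Let $m_\to$ be the tuple of limiting messages that enter a constraint $a$.
Lemma~\ref{Lem_sparse} shows that
\begin{align*}
\sH(\sigma\mid\cD^+,\cT(t))&\geq g(t)-\tfrac{\gamma d}k\,I(\sigma_{\partial a};J_a\mid F_a,m_\to)-o(\gamma),\\
g(t')&\geq\sH(\sigma\mid\cD^+,\cT(t'))+\tfrac{\gamma d}k\,I(\sigma_{\partial a};F_a\mid J_a,m_\to)-o(\gamma).
\end{align*}
The messages of $\cT(t)$ have law $\nu_s$.
Hence, by Lemma~\ref{Lem_restart}, BP for $\cD_{t'}$ started from them converges to $\cT(t')$.
Thus {\bf DET} gives $\sH(\sigma\mid\cD^+,\cT(t'))\geq\sH(\sigma\mid\cD^+,\cT(t))$.

By the chain rule, the second of the two mutual informations minus the first equals
$$H(\sigma_{\partial a}\mid J_a,m_\to)-H(\sigma_{\partial a}\mid F_a,m_\to)=\E H(\pi_a)-k\,\E[H(m^s_v)\mid a\text{ is present}],\qquad v\in\partial a.$$
Finally, $sd\,\E[H(m^s_v)\mid a\text{ is present}]=\E[d_oH(m^s_o)]$.
Summing over $s/\gamma$ steps and letting $\gamma\to0$, we obtain $g(s)\geq S(s)$.\qed

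\section{The gap}\label{Sec_gap}

\subsection{The Bethe free energy}
Let $d_v$ be the degree of $v$ in $G_s$.
For $b\in[-1,1]^n$ the \emph{Bethe free energy} of $G_s$ is
$$\cB(b)=\sum_v(1-d_v)H(b_v)+\sum_{a\in G_s}\Psi_a(b_{\partial a}),\qquad
\Psi_a(b_{\partial a})=\max_\pi\{H(\pi)+\E_\pi\ln\psi_a\},$$
where $\pi$ ranges over the laws on $\{\pm1\}^k$ with mean $b_{\partial a}$.
The functions $\Psi_a$ are continuous on the closed cube and smooth in its interior.
There the maximiser has the form $\pi\propto\psi_a(\omega)\exp(\sum_j\lambda_j\omega_j)$.
By Legendre duality $\nabla\Psi_a=-\lambda$ and $\nabla^2\Psi_a=-\Gamma_a^{-1}$, where $\Gamma_a$ is the covariance matrix of $\pi$.

At the limiting marginals on the tree the maximiser is $\pi_a$.
So the partial derivative of $\cB$ at $v$ is $(d_v-1)\operatorname{artanh}m^s_v-\sum_a\operatorname{artanh}m^s_{v\to a}$, which vanishes by \eqref{eqBP}.
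Write $m(x)\in\mathbb R^n$ for the vector of marginals $m_v^{s,\ell}(x)$.
Under an admissible law, as $n\to\infty$ and then $\ell\to\infty$, we therefore have in probability
\begin{equation}\label{eqCrit}
\|\nabla\cB(m(\sigma))\|_1\to0,\qquad n^{-1}\cB(m(\sigma))\to S(s)+E(s),
\end{equation}
where $E(s)=\lim n^{-1}\E\ln\psi_{G_s}(\sigma)$.

Given $(G_s,\tau)$, let $\Pi_R$ be the orthogonal projection that averages a vector over the variables of each depth-$R$ type.
These types record the spins $\tau$ and the free ports.
In Section~\ref{Sec_local} we prove that the states close to that of $\tau$ add very little weight.

\begin{proposition}\label{Prop_flat}
There are $C,\delta_1>0$ such that for any $0<\delta<\delta_1$ and $\eta>0$ the following holds for all small enough $\eps>0$, all $\ell\geq1$ and all $0<s<1$.
Let $(G_s,\tau)$ be planted, put $R_*=\ell+\lceil\eps^{-2}\rceil$, and let $\cX$ be the set of all $x\in\{\pm1\}^n$ such that
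\begin{description}
\item[N1] $\|\nabla\cB(m(x))\|_1\leq\eps$ and $\|\nabla\cB(m(\tau))\|_1\leq\eps$,
\item[N2] $\|m(x)-m(\tau)\|\leq\delta$,
\item[N3] $\|\Pi_{R_*}(x-m(x))\|\leq\eps$.
\end{description}
Then, outside an exponentially unlikely event,
$$\frac1n\ln\sum_{x\in\cX}\psi_{G_s}(x)\leq\frac1n\cB(m(\tau))+\frac{C\delta^2}{\ln^2\delta}+\eta.$$
\end{proposition}

\subsection{Two states}
Consider a sequence of random triples $(G,\sigma,\sigma')$ such that both $(G,\sigma)$ and $(G,\sigma')$ are admissible and all joint local statistics converge in probability to constants.
The order of the constraints is chosen independently of the triple.
Primes mark the objects that are derived from $\sigma'$.
On the limiting tree put
$$\delta_s^2=\E(m^s_{v\to a}-m'^s_{v\to a})^2,\qquad\text{and let}\qquad\cI(s)=\sH(\cT_s'\mid G_s,\cT_s).$$
Suppose that $s_0\leq s\leq s'\leq s_1$.
By Lemma~\ref{Lem_restart} and Proposition~\ref{Prop_stable}, given $G_{s'}$ each of $\cT_s$, $\cT_{s'}$ determines the other, and likewise for $\sigma'$.
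Hence {\bf DET} gives
\begin{equation}\label{eqSame}
\cI(s')=\sH(\cT_s'\mid G_{s'},\cT_s)\leq\cI(s).
\end{equation}

\begin{lemma}\label{Lem_upper}
If $\delta_s$ is small enough, then $\cI(s)\leq C\delta_s^2/\ln^2\delta_s$, where the right side is read as zero if $\delta_s=0$.
\end{lemma}
\begin{proof}
Let $Y,Y'$ be labels for $\cT_s,\cT_s'$.
Given $(G_s,Y,Y')$, independently draw $\tau$ from the law of $\sigma$ given $(G_s,Y)$ and $\tau'$ from the law of $\sigma'$ given $(G_s,Y')$.
Then $(G_s,\tau)$ and $(G_s,\tau')$ are distributed as $(G_s,\sigma)$ and $(G_s,\sigma')$, and their labels are $Y$ and $Y'$.
Therefore
\begin{equation}\label{eqSplit}
H(\tau'\mid G_s,\tau)=H(Y'\mid G_s,Y)+H(\sigma'\mid G_s,Y').
\end{equation}

The marginals are Lipschitz functions of the messages, so $\E(m^s_o-m'^s_o)^2\leq C_1^2\delta_s^2$ for a constant $C_1$.
Fix $\delta\in(C_1\delta_s,\delta_1)$ and $\eta>0$.
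Pick $\eps$ small enough, then $\ell$ large enough, and then sufficiently fine and accurate labels.
We claim that $\tau'\in\cX$ with probability at least $1-\eta$.

Condition {\bf N1} holds with high probability by \eqref{eqCrit}.
Moreover, with high probability $\|m(\tau)-\bar m\|\leq\eps/2$ and $\|m(\tau')-\bar m'\|\leq\eps/2$, as these are local statistics of a single admissible pair.
This implies {\bf N2}.
As for {\bf N3}, the number of depth-$R_*$ types is bounded independently of the labels.
Further, the class $T$ of variables of a given type is independent of $\tau'$ given $(G_s,Y')$.
Expanding the square and applying Corollary~\ref{Cor_sym}, we see that
$\E\big[(n^{-1}\sum_{v\in T}(\tau'_v-\bar m'_v))^2\big]$
can be made arbitrarily small.
Hence $\|\Pi_{R_*}(\tau'-\bar m')\|\leq\eps/2$ with probability close to one, and the claim follows.

Any law on $\cX$ has entropy plus mean of $\ln\psi_{G_s}$ at most $\ln\sum_{x\in\cX}\psi_{G_s}(x)$.
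So Proposition~\ref{Prop_flat} and \eqref{eqCrit} yield
$$n^{-1}H(\tau'\mid G_s,\tau)+E(s)\leq S(s)+E(s)+C\delta^2/\ln^2\delta+O(\eta).$$
By \eqref{eqSplit} and Proposition~\ref{Prop_lower}, in the limit the left side is at least $\cI(s)+S(s)+E(s)$.
Let $\eta\to0$ and $\delta\downarrow C_1\delta_s$.
\end{proof}

\begin{lemma}\label{Lem_decay}
There is $c>0$ such that for all $s\in[s_0,s_1)$ with $\delta_s^2\leq2q(s_0)$ we have
$\cI(s)-\cI(s+\gamma)\geq c\gamma\delta_s^2-o(\gamma)$ as $\gamma\downarrow0$.
\end{lemma}
\begin{proof}
Let $B$ be the batch of constraints with times in $(s,s+\gamma]$, with their positions and signs.
In the null model, given $G_s$, they choose free ports uniformly without replacement, and their signs are uniform.
We write $\E_0$ for the expectation under this law.
Let $D(V)$ be the expected Kullback--Leibler divergence of the law of $B$ given $(G_s,V)$ from it.
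By \eqref{eqSame}, $\cI(s)-\cI(s+\gamma)$ is the limit of
$$n^{-1}I(Y';B\mid G_s,Y)=n^{-1}\big(D(Y,Y')-D(Y)\big).$$
For a constraint $a$ with variables $v_1,\ldots,v_k$ put
$$L_a=\sum_{I\subset[k]}\hat\psi_I\prod_{j\in I}J_{a,j}\,m^s_{v_j\to a}.$$
On the tree, this is the density of $J_a$ given the incoming messages.

In the planted model the positions of $B$ have the null law even given $(G_s,\sigma)$.
So they contribute $o(n)$ to $D(Y)$.
By Lemma~\ref{Lem_sparse} and \eqref{eqCross}, the entropy of the signs given $(\cD_s,Y)$ is at least $|B|(k\ln2-\E\ln L_a)-o(\gamma)n$.
Hence
\begin{equation}\label{eqOne}
D(Y)\leq|B|\,\E\ln L_a+o(\gamma)n.
\end{equation}

At a free port the message equals the marginal.
So the labels provide approximations $\bar L_a,\bar L_a'$ to $L_a,L_a'$ for any possible position of $a$.
The variational formula for the Kullback--Leibler divergence gives
\begin{equation}\label{eqTwo}
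D(Y,Y')\geq\E\sum_{a\in B}\ln\sqrt{\bar L_a\bar L_a'}-\E\ln\E_0\prod_{a\in B}\sqrt{\bar L_a\bar L_a'}.
\end{equation}
Since both assignments have the local statistics of the planted tree, the first term on the right is asymptotic to $|B|\,\E\ln L_a$.

To bound the second term, note that a message $m^s_{v\to a}$ does not depend on $U_a$.
Therefore the empirical law of $(\bar m,\bar m')$ on the free ports tends to that of $(m^s_{v\to a},m'^s_{v\to a})$.
Let $r=\E[m^s_{v\to a}m'^s_{v\to a}]=q(s)-\delta_s^2/2\geq0$.
For a single constraint on independent uniform free ports we obtain in the limit $\E_0\bar L_a=\E_0\bar L_a'=1$ and
$$\E_0(\bar L_a-\bar L_a')^2=2\sum_{I\neq\emptyset}\hat\psi_I^2\big(q(s)^{|I|}-r^{|I|}\big)\geq\delta_s^2\sum_{I\neq\emptyset}\hat\psi_I^2\,q(s_0)^{|I|-1}.$$
As $\bar L_a,\bar L_a'$ are bounded, this gives $\E_0\sqrt{\bar L_a\bar L_a'}\leq1-c\delta_s^2$.
Conditioning on earlier members of the batch changes this bound by $O(\gamma)$, because $s_1<1$.
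Thus the second term in \eqref{eqTwo} contributes at least $|B|(c\delta_s^2-O(\gamma))$.
Now subtract \eqref{eqOne}.
\end{proof}

\begin{proposition}\label{Prop_rigid}
There is $\delta_*>0$, independent of the sequence of triples, such that $\delta_{s_0}\leq\delta_*$ implies $\delta_{s_0}=0$.
\end{proposition}
\begin{proof}
By Proposition~\ref{Prop_stable}, a bounded number of Lipschitz BP rounds applied to $m^{s_0}$ approximates $m^s$ to any given accuracy, uniformly in $s$.
So by choosing $\delta_*$ small we can make $\sup_{s\in[s_0,s_1]}\delta_s$ as small as we please.
Lemma~\ref{Lem_upper} then shows that $\cI(s)$ is small and that $\cI(s)\ln^2\cI(s)\leq C\delta_s^2$.

The function $\cI$ is non-increasing, and hence differentiable almost everywhere.
Lemma~\ref{Lem_decay} gives $\cI'\leq-c\,\cI\ln^2\cI$ almost everywhere.
So, as long as $\cI>0$, the non-increasing function $1/\ln(1/\cI)$ has derivative at most $-c$.
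If $\delta_*$ is small enough, then its initial value is less than $c(s_1-s_0)/2$.
Consequently $\cI$ vanishes from $s=(s_0+s_1)/2$ on.
For this $s$, Lemma~\ref{Lem_decay} forces $\delta_s=0$.
Finally, by Lemma~\ref{Lem_restart} the same procedure recovers $m^{s_0}$ from $m^s$ and $m'^{s_0}$ from $m'^s$.
Hence $\delta_{s_0}=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_gap}}\label{Sec_proofgap}
Let $\delta<\delta_*/3$, and let $\ell$ be so large that $m^{s_0,\ell}_{v\to a}$ is within $\delta/4$ of $m^{s_0}_{v\to a}$ in $L^2$.
Assume for contradiction that along a subsequence there are triples for which $\delta\leq\Delta(\sigma,\sigma')\leq2\delta$ has probability $e^{-o(n)}$.
Condition on this event.

The vector of all joint local statistics lies in a compact metrisable space.
So along a further subsequence there is a point every neighbourhood of which has conditional probability bounded away from zero.
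Condition on a sufficiently slowly shrinking neighbourhood of this point.
Then both marginals are admissible, and the local statistics converge in probability to constants.
As $\Delta^2$ is a local statistic, we obtain $\delta/2\leq\delta_{s_0}\leq3\delta$.
This contradicts Proposition~\ref{Prop_rigid}.\qed

\subsection{Proof of Theorem~\ref{Thm_shatter}}
Choose $s_0$ such that $Q(s_0\theta)\geq Q(\theta^-)-\eps/2$.
Then choose $\delta$ small and $\ell$ large.
Call a pair of assignments \emph{bad} if $\delta\leq\Delta(x,y)\leq2\delta$.

For each $G$ take a measure on the bad pairs whose two marginals are at most $\mu_G$ and whose total mass $w(G)$ is maximum.
It extends to a coupling of $\mu_G$ with itself.
So by Theorem~\ref{Thm_gap} the planted mean of $w(G)$ is exponentially small.
By maximality, every bad pair has a member at which the corresponding marginal equals $\mu_G$.
Discard all such assignments, whose total mass is at most $2w(G)$.

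Let $m(x)$ be the vector of marginals after $\ell+1$ rounds at time $s_0$.
On the planted tree, $\E[\sigma_om_o(\sigma)]$ and $\E[m_o(\sigma)^2]$ have a common value $Q_*$, and $Q_*\geq Q(s_0\theta)$ by \eqref{eqThin}.
Also discard every $x$ for which one of the local statistics $\E_U\langle x,m(x)\rangle$ and $\E_U\|m(x)\|^2$ differs from $Q_*$ by more than $\delta$.

Among the remaining assignments there is no bad pair.
Hence, by the triangle inequality, $\Delta(x,y)<\delta$ is an equivalence relation on them.
Let $\cC_1,\ldots,\cC_N$ be its classes.
It is exponentially unlikely that a Gibbs sample is discarded, first in the planted model and then, by Lemma~\ref{Lem_quiet}, in the null model.
So Markov's inequality gives {\bf SH1}.
Changing one spin affects only boundedly many messages, which gives {\bf SH3}.
Further, for $x,y\in\cC_i$ we have $\E_U\|m(x)-m(y)\|^2\leq C\delta^2$.
Thus, for any $x\in\cC_i$,
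$$\|\bar\sigma_i\|^2\geq2\,\E_U\langle\bar\sigma_i,m(x)\rangle-\E_U\|m(x)\|^2\geq Q_*-C\delta,$$
which gives {\bf SH4}.

It remains to prove {\bf SH2}.
Pick $\theta<\theta^+<\tcond$ and let $\rho=\theta/\theta^+$.
Let $(G^+,\sigma)$ be planted with parameter $\theta^+$, signs $J^+$ and weight function $\psi^+$.
Obtain $G$ by thinning, and draw $\sigma'$ from $\mu_G$ independently.
With messages computed in $G$, put
$$L_a(J;x)=\E_U\sum_{I\subset[k]}\hat\psi^+_I\prod_{j\in I}J_j\,m^{s_0,\ell}_{v_j\to a}(x),\qquad
\Lambda(x)=\frac1M\sum_a\big[L_a(J_a^+;x)-\rho L_a(J_a;x)-(1-\rho)\big].$$
If $G^+$ is drawn from the null model instead, then given $(G,\sigma')$ the summands of $\Lambda(\sigma')$ are independent, bounded and centred.
By Hoeffding's inequality and Lemma~\ref{Lem_quiet}, the event $\Lambda(\sigma')>\delta$ is therefore exponentially unlikely in the planted model as well.

On the other hand, $\Lambda(\sigma)$ is a local statistic.
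Let $q_\ell\geq q(s_0)$ be the second moment of $m^{s_0,\ell}_{v\to a}$ on the tree, and let $\kappa=\sum_{I\neq\emptyset}(\hat\psi_I^+)^2q_\ell^{|I|}$.
On the tree $\E L_a(J_a^+;\sigma)=1+\kappa$ and $\E L_a(J_a;\sigma)=1+\rho\kappa$.
So $\Lambda(\sigma)$ concentrates exponentially at $(1-\rho^2)\kappa$, which is bounded away from zero independently of $\delta$ and $\ell$.
Since $|\Lambda(\sigma)-\Lambda(\sigma')|\leq C\Delta(\sigma,\sigma')$, for small $\delta$ the event $\Delta(\sigma,\sigma')<\delta$ is exponentially unlikely.
Given $G$, the assignments $\sigma,\sigma'$ are independent Gibbs samples.
Hence Lemma~\ref{Lem_quiet} shows that $\E\sum_i\mu_G(\cC_i)^2$ is exponentially small in the null model.
This proves {\bf SH2}.\qed

\subsection{Proof of Theorem~\ref{Thm_plateau}}
Let $P_t$ be the semigroup of the dynamics, a positive semidefinite contraction of $L^2(\mu_G)$.
We write $(\cdot,\cdot)$ and $|\cdot|$ for the inner product and the norm of this space.
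Then $\cA_G(t)=n^{-1}\sum_v(\sigma_v,P_t\sigma_v)\geq0$.

For the lower bound we may therefore assume that $\theta>\trec$.
Apply Theorem~\ref{Thm_shatter} with $\eps/2$.
By {\bf SH3} the dynamics can only change clusters by passing through the complement of their union.
By stationarity and {\bf SH1}, it visits this complement by time $e^{cn/2}$ with probability $o(1)$.
Let $f_v$ equal $\bar\sigma_{i,v}$ on $\cC_i$ and zero elsewhere.
Then $|P_tf_v-f_v|=o(1)$ uniformly for $t\leq e^{cn/2}$, and so
$$(\sigma_v,P_t\sigma_v)\geq2(\sigma_v,P_tf_v)-(f_v,P_tf_v)=|f_v|^2-o(1).$$
Average over $v$ and use {\bf SH4}.

For the upper bound let $E_v$ be the conditional expectation given all spins at least $\ell$ generations away from $v$.
Put $g=P_t\sigma_v$.
The Dirichlet form of $g$ is at most $1/t$ by the spectral theorem.
So the Poincar\'e inequality for a block of bounded size gives $|g-E_vg|^2\leq C_\ell/t$.
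Since $|g|^2\leq(\sigma_v,g)$, we get
$$(\sigma_v,g)\leq|E_v\sigma_v|\,|g|+\sqrt{C_\ell/t}\leq\tfrac12|E_v\sigma_v|^2+\tfrac12(\sigma_v,g)+\sqrt{C_\ell/t}.$$
Up to the variables close to short cycles, $n^{-1}\sum_v|E_v\sigma_v|^2$ is the Gibbs average of a local statistic.
By Lemma~\ref{Lem_quiet} it is at most $Q(\theta)+\eps/2$ with high probability if $\ell$ is large.
Finally, choose $t_0$ large in terms of $\ell$ and $\eps$.\qed

\section{Conditioning on the local structure}\label{Sec_local}

\noindent
The aim in this section is to prove Proposition~\ref{Prop_flat}.
Throughout, $(G_s,\tau)$ is planted.
We write $o_\eps(1)$ for a term that tends to zero with $\eps$, uniformly in $n$, $s$, $\ell$ and $R$.

\subsection{The first moment}
The following is the conditional first moment bound of~\cite{BCO}, with $\tau$ included in the local structure.

\begin{lemma}\label{Lem_first}
Fix $R$ and $\eps>0$.
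Outside an exponentially unlikely event, for all $b$ simultaneously, the total weight $\sum\psi_{G_s}(x)$ of the assignments $x$ with $\Pi_Rx=b$ and $\|\Pi_{R+1}x-b\|\leq2\eps$ is at most $\exp(\cB(b)+o_\eps(1)n)$.
\end{lemma}
\begin{proof}
The \emph{class} of a matched variable port consists of its number and the depth-$R$ type of its variable.
A constraint port inherits the class of its partner.
Any rematching that respects the classes preserves the planted probability.

It also preserves all depth-$j$ types for $j\leq R$, by induction on $j$.
Indeed, suppose that port $i$ of $v$ is now attached to a constraint $a$, in the place of port $i$ of $w$.
The other neighbours of $a$ have the same depth-$(j-1)$ types as its former neighbours.
So the $i$th branch of $v$ agrees to depth $j$ with the former $i$th branch of $w$, and $w$ had the same type as $v$.

Hence, given $\tau$, the signs and all classes, the matching is uniform among those that respect the classes.
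We condition on this information, which determines $\Pi_R$ and the value of $\cB$ at every $b=\Pi_Rx$.
Group the constraints by their signs and the classes of their $k$ ports.
For an assignment $x$ let $\hat\pi_a$ be the empirical law of the vectors $x_{\partial a'}$ over the group of $a$, and let $\hat b_a$ be its mean.
The depth-$(R+1)$ type of a variable determines the groups of the adjacent constraints.
So, by Jensen's inequality, $\|\Pi_{R+1}x-b\|\leq2\eps$ implies
\begin{equation}\label{eqClose}
\sum_a\sum_{j\in[k]}\big(\hat b_{a,j}-(b_{\partial a})_j\big)^2\leq4d\eps^2n.
\end{equation}

There are at most $\exp\sum_vH(b_v)$ assignments $x$ with $\Pi_Rx=b$.
Fix one.
The spins seen by the constraint ports are distributed as independent spins with means given by $b$, conditioned on the sum in each class being equal to its expectation.
This condition has probability $n^{-O(1)}$.
So a given choice of the laws $\hat\pi_a$ has probability at most $n^{O(1)}\exp(-\sum_aD_a)$, where $D_a$ is the divergence of $\hat\pi_a$ from the product law with mean $b_{\partial a}$.
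We have $D_a\geq\sum_jH(\hat b_{a,j})-H(\hat\pi_a)$, and the weight of $x$ is $\exp\sum_a\E_{\hat\pi_a}\ln\psi_a$.
Hence the expected contribution of this choice is at most
$$n^{O(1)}\exp\Big(\sum_vH(b_v)+\sum_a\Big[\Psi_a(\hat b_a)-\sum_jH(\hat b_{a,j})\Big]\Big).$$
By \eqref{eqClose} and uniform continuity, the exponent is $\cB(b)+o_\eps(1)n$.
There are only polynomially many choices of $b$ and $\hat\pi$.
The assertion follows from Markov's inequality with threshold $e^{\eps n}$.
\end{proof}

\subsection{Small sets}
For $b\in[-1+c_0,1-c_0]^n$ let $K(b)=-\nabla^2\cB(b)$.
This matrix has a bounded number of non-zero entries per row.
The entries are bounded, and they are Lipschitz functions of the nearby coordinates of $b$.
On small sets $K(b)$ is almost positive semidefinite.

\begin{lemma}\label{Lem_small}
There are $c,C>0$ such that for small $\delta>0$ and any $\eps>0$ the following holds outside an exponentially unlikely event.
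For all $b$ as above and all $y\in[-2,2]^n$ with at most $\delta n$ non-zero entries,
$$\langle y,K(b)y\rangle\geq-C\delta^c\|y\|^2-C\eps.$$
\end{lemma}
\begin{proof}
Let $p=\lfloor c_1\ln(1/\delta)\rfloor$ for a small constant $c_1$.
Consider $j$ variables and $r$ constraints joined by $i$ edges, where $2r\leq i\leq dj$.
The expected number of such configurations is at most
$$\binom nj\binom Mr2^{kr}(j/n)^i\leq C^j(j/n)^{i-r-j}.$$
Summing, we see that it is exponentially unlikely that one exists with
\begin{equation}\label{eqExcess}
\eps n\leq j\leq\delta n\qquad\text{and}\qquad i-r-j\geq j/(3p).
\end{equation}
We may also assume that at most $\eps n$ variables lie on cycles with at most $p$ constraints.
Setting $y$ to zero on these changes the quadratic form by $O(\eps)$.

Let $w_v=y_v/\sqrt{1-b_v^2}$.
Form the hypergraph on the support of $y$ whose hyperedges are the intersections $e$ of the sets $\partial a$ with the support.
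Let $\Sigma_e$ be the correlation matrix of the spins in $e$ under the maximiser of $\Psi_a$.
By compactness these matrices are uniformly positive definite, and their off-diagonal entries are at most some $r_0<1$ in absolute value.
Minimising $w^\top\Sigma^{-1}w$ over some of the coordinates leaves the corresponding form of the principal submatrix on the others.
Therefore
\begin{equation}\label{eqForm}
n\langle y,K(b)y\rangle\geq\sum_vw_v^2+\sum_e\Big(w_e^\top\Sigma_e^{-1}w_e-\sum_{v\in e}w_v^2\Big).
\end{equation}

We now dismantle the hypergraph.
Hyperedges of size one contribute nothing and can be dropped.
Deleting a vertex of degree at most one does not increase the right side of \eqref{eqForm}, by the same fact about submatrices.

Next, suppose that $v_0,\ldots,v_p$ is a \emph{bare path}, i.e., its $p$ hyperedges have size two and its inner vertices have degree two.
Let $r_1,\ldots,r_p$ be the correlations along the path and let $r_*=\prod r_i$.
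Deleting the hyperedges and the inner vertices removes the terms
$$\sum_{i=1}^p\frac{(w_{v_i}-r_iw_{v_{i-1}})^2}{1-r_i^2}-w_{v_p}^2\ \geq\ \frac{(w_{v_p}-r_*w_{v_0})^2}{1-r_*^2}-w_{v_p}^2\ \geq\ -r_0^p\big(w_{v_0}^2+w_{v_p}^2\big),$$
where the first inequality is Cauchy--Schwarz.
A vertex is the end of at most $d$ deleted paths.
So the total loss is at most $dr_0^p\sum_vw_v^2\leq C\delta^cn\|y\|^2$.

Suppose that no operation applies and that $j$ vertices, $r$ hyperedges and $i$ incidences remain.
The incidence graph has minimum degree two, and no component is a cycle.
Suppressing its nodes of degree two leaves a multigraph of minimum degree three with at most $3(i-r-j)$ edges.
Each of these replaces a path with at most $2p$ edges.
Hence $2j\leq i\leq6p(i-r-j)$.
As no configuration satisfies \eqref{eqExcess}, we conclude that $j<\eps n$.
The remaining terms are thus $O(\eps n)$.
\end{proof}

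\subsection{Proof of Proposition~\ref{Prop_flat}}
Assume the conclusion of Lemma~\ref{Lem_small}, and that of Lemma~\ref{Lem_first} for all $\ell\leq R<R_*$.
Let $x\in\cX$ and write $m=m(\tau)$ and $\xi=m(x)-m$.
The index $\|\Pi_Rm(x)\|^2$ is non-decreasing in $R$ and bounded by one.
So there is $\ell\leq R<R_*$ with $\|(\Pi_{R+1}-\Pi_R)m(x)\|\leq\eps$.
Since $m$ is a function of the depth-$\ell$ type, we get
\begin{equation}\label{eqIndex}
\|\Pi_{R+1}\xi-\Pi_R\xi\|\leq\eps.
\end{equation}
Moreover, {\bf N3} gives $\|\Pi_{R+1}x-\Pi_Rx\|\leq2\eps$ and $\|\Pi_Rx-\Pi_Rm(x)\|\leq\eps$.

Let $w=\Pi_R\xi$, so that $\Pi_Rm(x)=m+w$ and $\|w\|\leq\delta$.
There are only polynomially many pairs $(R,\Pi_Rx)$, and $\cB(\Pi_Rx)=\cB(m+w)+o_\eps(1)n$.
By Lemma~\ref{Lem_first} it therefore suffices to show that
$$n^{-1}\big(\cB(m+w)-\cB(m)\big)\leq C\delta^2/\ln^2\delta+O(\eps).$$
Let $K_t=K(m+tw)$.
By {\bf N1} and Taylor's formula, the left side is $-\int_0^1(1-t)\langle w,K_tw\rangle\,dt+O(\eps)$.
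So we need to bound $\langle w,K_tw\rangle$ from below.

We split $w$ into a sparse part and a uniformly small part.
Let $\phi_v=0$ if $|w_v|\leq\delta^{1/2}$ and $\phi_v=\pi/2$ if $|w_v|\geq\delta^{1/4}$.
In between, let $\phi_v$ be linear in $\ln|w_v|$.
Put $y=w\sin\phi$ and $z=w\cos\phi$.
The inequality $\alpha\alpha'\ln^2(\alpha/\alpha')\leq(\alpha-\alpha')^2$ for $\alpha,\alpha'>0$ shows that
\begin{equation}\label{eqIMS}
|w_uw_v|(\phi_u-\phi_v)^2\leq C(w_u^2+w_v^2)/\ln^2\delta.
\end{equation}
Consequently,
\begin{equation}\label{eqParts}
\langle w,K_tw\rangle-\langle y,K_ty\rangle-\langle z,K_tz\rangle=\frac1n\sum_{u,v}(K_t)_{uv}w_uw_v\big(1-\cos(\phi_u-\phi_v)\big)=O(\delta^2/\ln^2\delta).
\end{equation}
The vector $y$ has at most $\delta n$ non-zero entries.
Hence Lemma~\ref{Lem_small} gives
\begin{equation}\label{eqY}
\langle y,K_ty\rangle\geq-C\delta^{2+c}-C\eps.
\end{equation}

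As for $z$, we have $|z_v|\leq\min\{|w_v|,\delta^{1/4}\}$.
The Lipschitz property of the entries of $K$ thus yields $\langle z,(K_t-K_0)z\rangle=O(\delta^{9/4})$.
Let $f=w\cos^2\phi$.
By the symmetry of $K_0$ and \eqref{eqIMS},
$$\langle z,K_0z\rangle-\langle f,K_0w\rangle=-\frac1{2n}\sum_{u,v}(K_0)_{uv}w_uw_v(\cos\phi_u-\cos\phi_v)^2=O(\delta^2/\ln^2\delta).$$
Now, $f$ is a function of the depth-$R$ type, so $K_0f$ is a function of the depth-$(R+1)$ type.
Hence \eqref{eqIndex} gives
$$\langle f,K_0\xi\rangle=\langle K_0f,\Pi_{R+1}\xi\rangle=\langle f,K_0w\rangle+O(\eps).$$
Finally, both $m$ and $m+\xi$ are nearly critical points of $\cB$ by {\bf N1}.
Expanding $\nabla\cB$ about $m$ and using {\bf N2}, we find $\|K_0\xi\|_1\leq C\delta^2+2\eps$.
Because $|f_v|\leq\delta^{1/4}$ for all $v$, it follows that $\langle f,K_0\xi\rangle=O(\delta^{9/4}+\eps)$.
Altogether,
\begin{equation}\label{eqZ}
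\langle z,K_tz\rangle=O(\delta^2/\ln^2\delta+\eps).
\end{equation}
The assertion follows from \eqref{eqParts}, \eqref{eqY} and \eqref{eqZ}.\qed

\end{document}
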